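\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[text={33pc,605pt},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\prob}{\mathbb P}
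\newcommand{\mean}{\mathbb E}
\newcommand{\Prob}{\mathrm P}
\newcommand{\Mean}{\mathrm E}
\newcommand{\mD}{\mathrm D}
\newcommand{\md}{\mathrm d}
\newcommand{\ind}{\mathbf 1}

\begin{document}

\title[A short proof of the QFCLT for the RCM on a random graph]{A short proof of the quenched invariance principle for the random conductance model on a random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the variable speed random walk on the infinite cluster of a stationary ergodic field of non-negative conductances on $\bbZ^d$, $d\ge2$. Deuschel, Nguyen and Slowik obtained a quenched invariance principle for this walk from the regularity of large balls and a $(p,q)$-moment condition. We give a short proof of their theorem, which needs only first moments of the positive conductances and of their inverses. The corrector is estimated at exit times of the walk, by means of one inequality for the Green function and a maximal ergodic lemma. Neither Moser iteration nor heat kernel bounds are used.
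\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The model}
Let $d\ge2$, let $E_d$ be the set of nearest neighbor edges of $\bbZ^d$, and let $\prob$ be a probability measure on $\Om=[0,\infty)^{E_d}$, with expectation $\mean$. We abbreviate the \emph{conductance} $\om(\{x,y\})$ to $\om_{xy}$. The shifts act by $(\tau_z\om)_{xy}=\om_{x+z,y+z}$. An edge $\{x,y\}$ is \emph{open}, written $x\sim y$, if $\om_{xy}>0$. The union of the infinite components of the graph of open edges is denoted by $\cC_\infty(\om)$.

\begin{assumption}\label{ass:law}
\begin{enumerate}[(i)]
\item The shifts preserve $\prob$ and act ergodically.
\item Every conductance has finite mean.
\item Almost surely $\cC_\infty$ is connected, and $\Om_0=\{0\in\cC_\infty\}$ has positive probability.
\end{enumerate}
\end{assumption}

Put $\prob_0=\prob[\,\cdot\mid\Om_0]$, with expectation $\mean_0$. Let $B^\om(x,r)$ be the closed ball for the graph distance of $\cC_\infty(\om)$. For $A\subset S\subset\cC_\infty(\om)$, let $\partial_S^\om A$ be the set of open edges joining $A$ to $S\setminus A$. The subscript is dropped when $S=\cC_\infty(\om)$. The following geometric hypothesis is that of \cite{DNS}.

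\begin{definition}[regular balls]
Fix $C_{\mathrm V}\in(0,1]$, $C_{\mathrm{riso}}>0$ and $C_{\mathrm W}\ge1$. A ball $B^\om(x,r)$ is \emph{regular} if $|B^\om(x,r)|\ge C_{\mathrm V}r^d$ and there is a connected set $\cS=\cS^\om(x,r)$ with $B^\om(x,r)\subset\cS\subset B^\om(x,C_{\mathrm W}r)$ such that
\begin{equation}\label{eq:riso}
|\partial^\om_{\cS}A|\;\ge\;C_{\mathrm{riso}}\,r^{-1}|A|
\qquad\text{whenever } A\subset\cS,\ |A|\le\tfrac12|\cS|.
\end{equation}
\end{definition}

\begin{assumption}[$\theta$-very regular balls]\label{ass:cluster}
There are $\theta\in(0,1)$ and a $\prob_0$-a.s.\ finite $N_0(\om)$ such that $B^\om(x,r)$ is regular whenever $n\ge N_0(\om)$, $x\in B^\om(0,n)$ and $r\ge n^{\theta/d}$.
\end{assumption}

The \emph{variable speed random walk} $X$ is the continuous-time Markov chain on $\cC_\infty(\om)$ with generator
\[
\cL^\om f(x)\;=\;\sum_{y\sim x}\om_{xy}\big(f(y)-f(x)\big).
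\]
Its law when started at the origin is $\Prob_0^\om$, with expectation $\Mean_0^\om$. We also set
\[
\mu^\om(x)=\sum_{y\sim x}\om_{xy}
\qquad\text{and}\qquad
\nu^\om(x)=\sum_{y\sim x}\frac1{\om_{xy}}.
\]

\subsection{Main result}

\begin{definition}
The \emph{quenched functional central limit theorem} (QFCLT) holds with covariance matrix $\Sigma^2$ if, for $\prob_0$-a.e.\ $\om$ and every $T>0$, the law of $X^{(n)}_t=\frac1nX_{n^2t}$ under $\Prob_0^\om$ converges weakly on $D([0,T],\bbR^d)$ to that of a Brownian motion with covariance matrix $\Sigma^2$.
\end{definition}

\begin{theorem}[Quenched invariance principle]\label{thm:main}
Let $d\ge2$. Suppose that Assumptions~\ref{ass:law} and~\ref{ass:cluster} hold and that
\begin{equation}\label{eq:moment}
\mean\big[\om(e)^{-1}\ind_{\om(e)>0}\big]<\infty\qquad\text{for all }e\in E_d.
\end{equation}
Then $X$ satisfies the QFCLT, and the covariance matrix is deterministic and non-degenerate.
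\end{theorem}

\begin{remark}
In \cite[Theorem~1.7]{DNS} the same conclusion is reached under Assumptions~\ref{ass:law} and~\ref{ass:cluster} and the condition that $\om(e)\in L^p(\prob)$ and $\om(e)^{-1}\ind_{\om(e)>0}\in L^q(\prob)$ for some $p,q\in[1,\infty]$ with
\[
\frac1p+\frac1q\;<\;\frac{2(1-\theta)}{d-\theta}.
\]
This condition implies \eqref{eq:moment}, so Theorem~\ref{thm:main} contains that result.
\end{remark}

\begin{remark}\label{rem:anchored}
Assumption~\ref{ass:cluster} is used only to derive an \emph{anchored isoperimetric inequality}: for $\prob_0$-a.e.\ $\om$ there is $c_0=c_0(\om)>0$ such that
\begin{equation}\label{eq:anchored}
|\partial^\om A|\;\ge\;c_0\,|A|^{(d-1)/d}
\qquad\text{for all finite connected }A\subset\cC_\infty(\om)\text{ with }0\in A.
\end{equation}
The theorem therefore remains true with \eqref{eq:anchored} in place of Assumption~\ref{ass:cluster}.
\end{remark}

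Invariance principles in $\prob$-probability go back to Kipnis and Varadhan \cite{KV86} and De Masi, Ferrari, Goldstein and Wick \cite{dMFGW89}. Quenched results were proved for uniformly elliptic conductances and Bernoulli percolation clusters in \cite{SS04,BB07,MP07}, for general i.i.d.\ conductances in \cite{ABDH13}, and for correlated percolation models in \cite{PRS16}.

For positive ergodic conductances on the full lattice, Biskup \cite{Bi11} showed that first moments suffice when $d=2$. Barlow, Burdzy and Tim\'ar \cite{BBT16} showed that moments of all orders below one do not. In higher dimensions, Andres, Deuschel and Slowik \cite{ADS15} required $1/p+1/q<2/d$, and Bella and Sch\"affner \cite{BS20} relaxed this to $1/p+1/q<2/(d-1)$. These two papers, like \cite{DNS}, bound the corrector uniformly on large balls by Moser iteration.

For $d\ge3$, Biskup, Chen, Kumagai and Wang \cite{BCKW21} found that such uniform sublinearity can fail once $1/p+1/q>2/(d-1)$. They proved a QFCLT without it, using heat kernel estimates, under $1/p+1/q<2/d$. They also proposed controlling the corrector only along the path of the walk, as Ba and Mathieu \cite{BM15} had done for periodic diffusions. That is the route taken here.

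\begin{example}[The full lattice]
If all conductances are positive, \eqref{eq:anchored} follows from the isoperimetric inequality of $\bbZ^d$. Hence the QFCLT holds for every stationary ergodic law with $\mean[\om(e)]<\infty$ and $\mean[1/\om(e)]<\infty$. For $d\ge3$ this is mentioned as an open problem in \cite{DNS}, and we know of no earlier proof.
\end{example}

\begin{example}[Percolation clusters]
Assumption~\ref{ass:cluster} concerns only the set of open edges. It is checked in \cite{DNS} for supercritical Bernoulli percolation and for a class of models with long-range correlations. Theorem~\ref{thm:main} allows these graphs to carry any jointly stationary and ergodic weights that are integrable together with their inverses.
\end{example}

\subsection{The method}
As usual, we write $X_t=M_t+\chi(\om,X_t)$, where $M$ is a martingale and $\chi$ is the corrector. We stop the walk when it leaves a box of size $n$ or when $|\chi|$ first exceeds $\ve n$. It then suffices to show that $\Mean_0^\om|\chi(\om,X_{\sigma_D})|=o(n)$, uniformly over the exit times $\sigma_D$ of subsets $D$ of the box. If $g$ is the Green function of $D$ with pole at the origin, then
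\[
\Mean_0^\om[f(X_{\sigma_D})]-f(0)\;=\;-\sum_e\om(e)\,\nabla g(e)\,\nabla f(e).
\]
The right-hand side involves only the gradient of $f$, and $\chi$ differs from a bounded function by a function whose gradient is small on average.

The difficulty is that $g$ is large near the origin. The Cauchy--Schwarz inequality must therefore be applied with a weight $g^\kappa$, $\kappa>1$, and this weight depends on the environment and on $D$. The key observation is that $g^\kappa$ is subharmonic away from the origin, and that averages against \emph{all} such weights obey a single weak type $(1,1)$ inequality. This is why first moments are enough. The resulting estimate (Proposition~\ref{prop:green}) also gives the non-degeneracy of the limit. It replaces the anchored Sobolev inequality, the weighted ergodic theorem, the $\ell^1$-sublinearity and the Moser iteration of \cite{DNS}.

The ingredients have the following sources. Section~\ref{sec:corrector} is classical; see \cite{MP07,Bi11}. The comparison of $\chi$ with bounded functions is used in \cite{DNS}, and Lemma~\ref{lem:iso} is a variant of \cite[Lemma~2.10]{DNS}. Anchored isoperimetry was applied to level sets of Green functions by Lyons, Morris and Schramm \cite{LMS08} and by Delmotte and Rau \cite{DR09}. The latter also deduced non-degeneracy from exit time bounds, in the isotropic case. The test function in Section~\ref{sec:green} is of the kind used by Boccardo and Gallou\"et \cite{BG89} for equations with measure data. The weak type inequality is a form of Hopf's maximal lemma \cite{Ho54}, proved by the filling scheme \cite{CO60}; see \cite{Me65} for the link with potential theory. The auxiliary function in its proof is the odometer of a divisible sandpile, cf.\ \cite{LMPU16}. What we believe to be new is the use of this maximal inequality to close the Green function estimate.

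\medskip
Section~\ref{sec:QIP} proves Theorem~\ref{thm:main}, using a deterministic estimate from Section~\ref{sec:green} and the maximal inequality of Appendix~\ref{app}. Apart from elementary facts on Markov chains and weak convergence, we quote only Birkhoff's theorem, Wiener's maximal inequality and the martingale functional central limit theorem.

\section{Quenched invariance principle}\label{sec:QIP}
Assumption~\ref{ass:law} is in force from now on. By stationarity, a property that holds for $\prob_0$-a.e.\ $\om$ holds $\prob_0$-a.s.\ at $\tau_x\om$ for all $x\in\cC_\infty(\om)$. We use this without further comment.

\subsection{Harmonic embedding and the corrector}\label{sec:corrector}
Define a finite measure $\pi$ on pairs $(\om,z)$ with $\om\in\Om_0$ and $z\sim0$ by
\[
\int G\,\md\pi\;=\;\mean_0\Big[\sum_{z\sim0}\om_{0z}\,G(\om,z)\Big].
\]
If one endpoint of an open edge lies in $\cC_\infty$, so does the other. Stationarity therefore gives
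\begin{equation}\label{eq:reversal}
\int G(\tau_z\om,-z)\,\md\pi\;=\;\int G(\om,z)\,\md\pi
\end{equation}
for non-negative or integrable $G$. For $\vp\colon\Om_0\to\bbR^d$ put $\mD\vp(\om,x)=\vp(\tau_x\om)-\vp(\om)$.

\begin{prop}[the corrector]\label{prop:corrector}
There are bounded measurable functions $\vp_k\colon\Om_0\to\bbR^d$ such that $\chi(\om,x)=\lim_k\mD\vp_k(\om,x)$ exists for $\prob_0$-a.e.\ $\om$ and all $x\in\cC_\infty(\om)$, and the following hold.
\begin{enumerate}[(i)]
\item $\chi(\om,0)=0$, and $\chi(\om,y)-\chi(\om,x)=\chi(\tau_x\om,y-x)$ for $x,y\in\cC_\infty(\om)$.
\item The functions $F_k(\om)=\sum_{z\sim0}\om_{0z}|\chi(\om,z)-\mD\vp_k(\om,z)|^2$ satisfy $\mean_0[F_k]\to0$.
\item $\Phi(\om,x)=x-\chi(\om,x)$ belongs to $L^2(\pi)$, and $\cL^\om\Phi(\om,\cdot)=0$ on $\cC_\infty(\om)$.
\end{enumerate}
\end{prop}

\begin{proof}
In $L^2(\pi;\bbR^d)$, project the function $(\om,z)\mapsto z$ orthogonally onto the closure of $\{\mD\vp:\vp\text{ bounded and measurable}\}$. Choose $\vp_k$ so that $\mD\vp_k$ converges to the projection in $L^2(\pi)$ and $\pi$-a.e. Then, $\prob_0$-a.s., $\vp_k(\tau_y\om)-\vp_k(\tau_x\om)$ converges for every open edge $\{x,y\}$ of the cluster. Summing along paths shows that $\chi$ exists. Property (i) is inherited from $\mD\vp_k$, and (ii) restates the convergence in $L^2(\pi)$.

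By (i), $\Phi(\tau_z\om,-z)=-\Phi(\om,z)$. Orthogonality and \eqref{eq:reversal} give, for every bounded measurable $\vp$,
\[
0\;=\;\int\Phi\cdot\mD\vp\,\md\pi\;=\;-2\,\mean_0\Big[\vp(\om)\cdot\sum_{z\sim0}\om_{0z}\Phi(\om,z)\Big].
\]
Thus $\Phi$ is a.s.\ harmonic at the origin, and by (i) at every vertex of the cluster.
\end{proof}

We use the martingale functional central limit theorem in the following form \cite[Section~3]{He82}. Let $(S_k)$ be a square integrable $\bbR^d$-valued martingale for a filtration $(\mathcal F_k)$, with $S_0=0$ and increments $\Delta_i=S_{i+1}-S_i$. Suppose that, for a deterministic matrix $A$ and every $\ve>0$, almost surely
\begin{equation}\label{eq:lindeberg}
\frac1k\sum_{i<k}\Mean\big[\Delta_i\Delta_i^{T}\,\big|\,\mathcal F_i\big]\to A,
\qquad
\frac1k\sum_{i<k}\Mean\big[|\Delta_i|^2\ind_{|\Delta_i|>\ve\sqrt k}\,\big|\,\mathcal F_i\big]\to0.
\end{equation}
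Then $t\mapsto\frac1nS_{\lfloor n^2t\rfloor}$ converges in law to a Brownian motion with covariance matrix $A$.

\begin{prop}[QFCLT for the martingale part]\label{prop:martingale}
For $\prob_0$-a.e.\ $\om$ the walk does not explode, and $M^{(n)}_t=\frac1n\Phi(\om,X_{n^2t})$ converges in law under $\Prob_0^\om$ to a Brownian motion with covariance matrix $\Sigma^2=\int\Phi\Phi^T\,\md\pi$.
\end{prop}

\begin{proof}
Let $(Y_i)$ be the jump chain of $X$, and put $\om_i=\tau_{Y_i}\om$ and $\bar\mu=\mean_0[\mu^\om(0)]$. By \eqref{eq:reversal}, the Markov chain $(\om_i)$ is stationary under the law $\bar\mu^{-1}\mu^\om(0)\,\prob_0(\md\om)$, which is equivalent to $\prob_0$.

This chain is ergodic. Indeed, if $I\subset\Om_0$ is invariant for it, then $x\mapsto\ind_I(\tau_x\om)$ is a.s.\ constant on the connected set $\cC_\infty(\om)$. So $I$ agrees $\prob_0$-a.s.\ with the shift invariant event $\bigcup_x\tau_x^{-1}I$, which is trivial. Birkhoff's theorem now gives, for $G\in L^1(\prob_0)$,
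\begin{equation}\label{eq:birkhoff}
\frac1k\sum_{i<k}\frac{G(\om_i)}{\mu^{\om_i}(0)}\;\longrightarrow\;\frac{\mean_0[G]}{\bar\mu}
\qquad\Prob_0^\om\text{-a.s., for $\prob_0$-a.e.\ }\om.
\end{equation}

By Proposition~\ref{prop:corrector}, $S_k=\Phi(\om,Y_k)$ is a $\Prob_0^\om$-martingale with $\Delta_i=\Phi(\om_i,Y_{i+1}-Y_i)$. Each $S_k$ takes finitely many values. Applying \eqref{eq:birkhoff} to $G=\sum_{z\sim0}\om_{0z}\Phi\Phi^T(\om,z)$ gives the first limit in \eqref{eq:lindeberg}, with $A=\Sigma^2/\bar\mu$. Applying it to $G=\sum_{z\sim0}\om_{0z}|\Phi(\om,z)|^2\ind_{|\Phi(\om,z)|>R}$ and letting $R\to\infty$ gives the second.

The $k$-th jump of $X$ occurs at time $J_k=\sum_{i<k}\eta_i/\mu^{\om_i}(0)$, where the $\eta_i$ are i.i.d.\ standard exponential variables independent of $(\om,Y)$. The sequence $(\om_i,\eta_i)$ is the product of an ergodic and an i.i.d.\ sequence, hence ergodic, and so $J_k/k\to1/\bar\mu$ a.s. Thus there is no explosion, and the number $k(t)$ of jumps up to time $t$ satisfies $k(n^2t)/n^2\to\bar\mu t$ locally uniformly. Since $M^{(n)}_t=\frac1nS_{k(n^2t)}$, the claim follows by composing with this time change.
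\end{proof}

\subsection{Sublinearity of the corrector at exit times}\label{sec:exit}
We first extract from Assumption~\ref{ass:cluster} the only geometric fact that we need.

\begin{lemma}[anchored isoperimetric inequality]\label{lem:iso}
Assumption~\ref{ass:cluster} implies \eqref{eq:anchored}.
\end{lemma}

\begin{proof}
Let $A\ni0$ be connected with $|A|=m$, and set $r=\lceil(2m/C_{\mathrm V})^{1/d}\rceil$. Since the cluster is infinite, $|\partial^\om A|\ge1$. We may therefore assume that $m$ is so large that $2m\ge N_0(\om)$ and $r\le m$.

Put $B=B^\om(0,2m)$. As $A\subset B^\om(0,m)$, we have $B^\om(y,r)\subset B$ for all $y\in A$. As $r^d\ge2m$, every ball $B^\om(x,r)$ with $x\in B$ is regular, and it has at least $C_{\mathrm V}r^d\ge2m$ vertices. Hence \eqref{eq:riso} applies to $A\cap\cS^\om(x,r)$. It shows that at least $C_{\mathrm{riso}}r^{-1}|A\cap B^\om(x,r)|$ edges of $\partial^\om A$ lie within $\cS^\om(x,r)$. A given edge lies within $\cS^\om(x,r)$ for at most $(3C_{\mathrm W}r)^d$ centers $x$. Summing over $x\in B$ gives
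\[
(3C_{\mathrm W}r)^d\,|\partial^\om A|
\;\ge\;\frac{C_{\mathrm{riso}}}r\sum_{x\in B}|A\cap B^\om(x,r)|
\;=\;\frac{C_{\mathrm{riso}}}r\sum_{y\in A}|B^\om(y,r)|
\;\ge\;C_{\mathrm{riso}}C_{\mathrm V}\,r^{d-1}m.
\]
Since $r\le2(2m/C_{\mathrm V})^{1/d}$, this proves the claim.
\end{proof}

Let $Q_n=\cC_\infty(\om)\cap[-n,n]^d$. For a finite set $D\subset\cC_\infty(\om)$ and a function $f\colon\cC_\infty(\om)\to\bbR$, write
\[
\sigma_D=\inf\{t\ge0:X_t\notin D\},
\qquad
\Gamma f(x)=\sum_{y\sim x}\om_{xy}\big(f(y)-f(x)\big)^2.
\]

\begin{definition}[maximal function]\label{def:max}
A \emph{subharmonic weight} is a finitely supported function $h\colon\cC_\infty(\om)\to[0,\infty)$ with $\cL^\om h(x)\ge0$ for all $x\ne0$. For $w\colon\cC_\infty(\om)\to[0,\infty)$, let $\cM w$ be the smallest $\lambda\in[0,\infty]$ such that
\begin{align}
\sum_{x\in Q_n}w(x)&\;\le\;\lambda\,n^d&&\text{for all integers }n\ge1,\label{eq:max1}\\
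\sum_xh(x)\,w(x)&\;\le\;\lambda\sum_xh(x)&&\text{for all subharmonic weights }h.\label{eq:max2}
\end{align}
For $F\colon\Om_0\to[0,\infty)$, let $F^*(\om)=\cM w$ with $w(x)=F(\tau_x\om)$.
\end{definition}

Theorem~\ref{thm:maximal} states that $\prob_0[F^*>\lambda]\le C\,\mean_0[F]/\lambda$. We apply it to $F(\om)=\nu^\om(0)$, which is integrable by \eqref{eq:moment}, and to the functions $F_k$ of Proposition~\ref{prop:corrector}. This gives
\begin{equation}\label{eq:good}
\cM\nu^\om<\infty\qquad\text{and}\qquad\inf_kF_k^*(\om)=0
\qquad\text{for $\prob_0$-a.e.\ }\om.
\end{equation}
For the rest of this section we fix an $\om$ for which \eqref{eq:anchored}, \eqref{eq:good} and the conclusions of Section~\ref{sec:corrector} hold, and we write $\chi(x)=\chi(\om,x)$. Proposition~\ref{prop:green} provides $K=K(\om)<\infty$ such that, for all $n\ge1$, all $D$ with $0\in D\subset Q_n$ and all $f$,
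\begin{align}
\big|\Mean_0^\om[f(X_{\sigma_D})]-f(0)\big|&\;\le\;K\,n\,(\cM\Gamma f)^{1/2},\label{eq:exitplace}\\
\Mean_0^\om[\sigma_D]&\;\le\;K\,n^2\,\big(|D|/n^d\big)^{1/(d+1)}.\label{eq:exittime}
\end{align}

\begin{prop}[sublinearity at exit times]\label{prop:sublinear}
We have
\[
\lim_{n\to\infty}\ \max_{0\in D\subset Q_n}\ \frac1n\,\Mean_0^\om\big[|\chi(X_{\sigma_D})|\big]\;=\;0.
\]
\end{prop}

\begin{proof}
Let $f_k(x)=|\chi(x)-\mD\vp_k(\om,x)|$. Then $f_k(0)=0$ and $|\chi|\le f_k+2\|\vp_k\|_\infty$. By Proposition~\ref{prop:corrector}(i) and the triangle inequality, $\Gamma f_k(x)\le F_k(\tau_x\om)$. Hence \eqref{eq:exitplace} yields
\[
\frac1n\,\Mean_0^\om\big[|\chi(X_{\sigma_D})|\big]\;\le\;\frac{2\|\vp_k\|_\infty}n+K\,F_k^*(\om)^{1/2}.
\]
Let $n\to\infty$, and then take the infimum over $k$, using \eqref{eq:good}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Convergence.} Fix $T>0$, $\ve\in(0,1)$ and an integer $L\ge2$. Let $\sigma$ be the exit time of $\{x\in Q_{Ln}:|\chi(x)|\le\ve n\}$. If $|\chi(X_\sigma)|\le\ve n$, then $X_\sigma\notin Q_{Ln}$, and so $|\Phi(\om,X_\sigma)|\ge(L-1)n$. Therefore
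\begin{align*}
\Prob_0^\om\Big[\sup_{t\le T}|\chi(X_{n^2t})|>\ve n\Big]
&\;\le\;\Prob_0^\om[\sigma\le n^2T]\\
&\;\le\;\frac{\Mean_0^\om[|\chi(X_\sigma)|]}{\ve n}
+\Prob_0^\om\Big[\sup_{t\le T}|M^{(n)}_t|\ge L-1\Big].
\end{align*}
The first term tends to zero as $n\to\infty$, by Proposition~\ref{prop:sublinear}. The second tends to zero as $n\to\infty$ and then $L\to\infty$, by Proposition~\ref{prop:martingale}. Thus $\sup_{t\le T}|X^{(n)}_t-M^{(n)}_t|\to0$ in $\Prob_0^\om$-probability. It follows that $X^{(n)}$ converges in law to a Brownian motion $W$ with covariance matrix $\Sigma^2$.

\emph{Non-degeneracy.} Suppose that $\Sigma^2v=0$ for a unit vector $v$, so that $v\cdot W\equiv0$. Choose an integer $L$ such that $\sup_{t\le1}|W_t|<L$ with probability greater than $1/2$. For $\delta>0$ let $D_n=\{x\in Q_{Ln}:|v\cdot x|\le\delta n\}$. By the convergence just proved, $\Prob_0^\om[\sigma_{D_n}\ge n^2]\ge1/2$ for large $n$.

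On the other hand, some coordinate of $v$ has modulus at least $d^{-1/2}$, so $|D_n|\le(2\sqrt d\,\delta n+1)(2Ln+1)^{d-1}$. Applying \eqref{eq:exittime} with $Ln$ in place of $n$ and letting $n\to\infty$, we obtain
\[
\tfrac12\;\le\;K\,L^2\,\big(2^d\sqrt d\,\delta/L\big)^{1/(d+1)}.
\]
This is false for small $\delta$.
\end{proof}

\section{A Green function estimate on graphs}\label{sec:green}

\subsection{Setup and preliminaries}
This section is deterministic. Let $(V,E)$ be an infinite connected subgraph of $(\bbZ^d,E_d)$ with $0\in V$, carrying positive weights $\om(e)$. We keep the notation of Section~\ref{sec:exit}, with $V$ in place of $\cC_\infty(\om)$, and omit the superscript $\om$. Orient the edges arbitrarily, and let $\nabla u(e)$ be the increment of $u$ along $e$. If $u$ has finite support, then for every $f$
\[
\cE(u,f)\;:=\;\sum_{e\in E}\om(e)\,\nabla u(e)\,\nabla f(e)
\;=\;-\sum_xu(x)\,\cL f(x)\;=\;-\sum_xf(x)\,\cL u(x).
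\]

Let $D\subset V$ be finite with $0\in D$. The \emph{Green function}
\[
g(x)\;=\;\Mean_0\Big[\int_0^{\sigma_D}\ind_{X_t=x}\,\md t\Big]
\]
is finite and non-negative, vanishes outside $D$, and has total mass $\Mean_0[\sigma_D]$. Dynkin's formula reads
\begin{equation}\label{eq:dynkin}
\Mean_0[f(X_{\sigma_D})]-f(0)\;=\;\sum_xg(x)\,\cL f(x)\;=\;-\cE(g,f).
\end{equation}
Taking $f=\ind_{\{x\}}$ with $x\in D$ shows that $\cL g=-\ind_{\{0\}}$ on $D$. Outside $D$ we have $\cL g\ge0$, since $g$ vanishes there. So $g$ is a subharmonic weight. For $\kappa>1$, convexity gives $\cL(g^\kappa)\ge\kappa g^{\kappa-1}\cL g$, and hence
\begin{equation}\label{eq:subharmonic}
g^\kappa\text{ is a subharmonic weight.}
\end{equation}

Below, $\|\cdot\|_p$ denotes the norm of $\ell^p(V)$.

\begin{lemma}[Sobolev inequality for the Green function]\label{lem:sobolev}
If \eqref{eq:anchored} holds, then
\[
\|g\|_{d/(d-1)}\;\le\;c_0^{-1}\sum_e|\nabla g(e)|.
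\]
\end{lemma}

\begin{proof}
For $s\ge0$ let $A_s=\{g>s\}$, which is a subset of $D$. If $A$ is a connected component of $A_s$, then
\[
\sum_{x\in A}\cL g(x)\;=\;\sum_{x\in A,\ y\notin A,\ y\sim x}\om_{xy}\big(g(y)-g(x)\big)\;<\;0,
\]
and therefore $0\in A$. So $A_s$ is either empty, or connected and contains the origin. Minkowski's inequality and \eqref{eq:anchored} now give
\[
\|g\|_{d/(d-1)}\;\le\;\int_0^\infty|A_s|^{(d-1)/d}\,\md s
\;\le\;\frac1{c_0}\int_0^\infty|\partial A_s|\,\md s
\;=\;\frac1{c_0}\sum_e|\nabla g(e)|.\qedhere
\]
\end{proof}

\subsection{Exit time and exit position}

\begin{prop}\label{prop:green}
Suppose that \eqref{eq:anchored} holds and that $\cM\nu<\infty$. Then there is $K<\infty$, depending only on $d$, $c_0$ and $\cM\nu$, such that \eqref{eq:exitplace} and \eqref{eq:exittime} hold for all $n\ge1$, all $D$ with $0\in D\subset Q_n$ and all $f\colon V\to\bbR$.
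\end{prop}

\begin{proof}
Set
\[
\kappa=1+\frac1d,\qquad u=n^{d-2}g,\qquad a=n^{-d}\sum_xu(x)^\kappa<\infty.
\]
The exponent is chosen so that $1<\kappa<2$ and $\kappa\le d/(d-1)$. Let $u_e$ be the larger of the values of $u$ at the two endpoints of $e$.

\smallskip
\emph{Step 1: a weighted energy bound.} The function $\psi(s)=1-(1+s)^{-1/d}$ satisfies $\psi(0)=0$, $\psi\le1$ and $\psi'(s)=\frac1d(1+s)^{-\kappa}$. Since $\psi'$ is decreasing and $\psi(u)$ vanishes outside $D$,
\begin{equation}\label{eq:energy}
\sum_e\frac{\om(e)\,|\nabla u(e)|^2}{(1+u_e)^\kappa}
\;\le\;d\,\cE\big(u,\psi(u)\big)
\;=\;d\,n^{d-2}\,\psi(u(0))
\;\le\;d\,n^{d-2}.
\end{equation}

\smallskip
\emph{Step 2: Cauchy--Schwarz.} Let $\xi\colon E\to[0,\infty)$ and put $w(x)=\sum_{e\ni x}\om(e)\xi(e)^2$. Assign each edge with $\nabla u(e)\ne0$ to the endpoint at which $u$ is larger. This endpoint lies in $D\subset Q_n$. Since $(1+s)^\kappa\le2(1+s^\kappa)$, we get
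\[
\sum_{e:\,\nabla u(e)\ne0}(1+u_e)^\kappa\,\om(e)\,\xi(e)^2
\;\le\;2\sum_{x\in Q_n}\big(1+u(x)^\kappa\big)\,w(x)
\;\le\;2\,n^d\,(1+a)\,\cM w.
\]
The last step uses \eqref{eq:max1}, and \eqref{eq:max2} with $h=u^\kappa$, which is allowed by \eqref{eq:subharmonic}. Together with \eqref{eq:energy} and the Cauchy--Schwarz inequality, this yields
\begin{equation}\label{eq:key}
\sum_e\om(e)\,|\nabla u(e)|\,\xi(e)\;\le\;n^{d-1}\big(2d\,(1+a)\,\cM w\big)^{1/2}.
\end{equation}

\smallskip
\emph{Step 3: $a$ is bounded.} Take $\xi=1/\om$, so that $w=\nu$. We apply H\"older's inequality with $|D|\le(3n)^d$, then Lemma~\ref{lem:sobolev}, and then \eqref{eq:key}:
\[
a^{1/\kappa}\;\le\;3\,n^{1-d}\,\|u\|_{d/(d-1)}
\;\le\;\frac{3\,n^{1-d}}{c_0}\sum_e|\nabla u(e)|
\;\le\;\frac3{c_0}\big(2d\,(1+a)\,\cM\nu\big)^{1/2}.
\]
Because $1/\kappa>1/2$, this bounds $a$ by a constant that depends only on $d$, $c_0$ and $\cM\nu$.

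\smallskip
\emph{Step 4: conclusion.} Take $\xi=|\nabla f|$, so that $w=\Gamma f$. Then \eqref{eq:dynkin} and \eqref{eq:key} give
\[
\big|\Mean_0[f(X_{\sigma_D})]-f(0)\big|
\;=\;n^{2-d}\,|\cE(u,f)|
\;\le\;n\,\big(2d\,(1+a)\,\cM\Gamma f\big)^{1/2},
\]
which is \eqref{eq:exitplace}. Finally, by H\"older's inequality,
\[
\Mean_0[\sigma_D]\;=\;n^{2-d}\,\|u\|_1
\;\le\;n^{2-d}\,|D|^{1-1/\kappa}\,(a\,n^d)^{1/\kappa}
\;=\;a^{1/\kappa}\,n^2\,\big(|D|/n^d\big)^{1/(d+1)},
\]
which is \eqref{eq:exittime}.
\end{proof}

\appendix
\section{Maximal ergodic theorem}\label{app}
Wiener's maximal inequality \cite{Wi39} (see also \cite[Chapter~6]{Kr85}) states that, for a measure preserving action of $\bbZ^d$, a non-negative $F\in L^1(\prob)$ and $\lambda>0$,
\begin{equation}\label{eq:wiener}
\prob\Big[\sup_{n\ge1}\,n^{-d}\sum_{x\in\bbZ^d\cap[-n,n]^d}F(\tau_x\om)>\lambda\Big]\;\le\;\frac{C_d\,\mean[F]}\lambda,
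\end{equation}
where $C_d$ depends only on $d$. We show that the larger maximal function of Definition~\ref{def:max} obeys the same kind of bound.

\begin{theorem}\label{thm:maximal}
Suppose that Assumption~\ref{ass:law} holds. Let $F\colon\Om_0\to[0,\infty)$ be $\prob_0$-integrable and let $\lambda>0$. Then $F^*\le\lambda$ outside an event of $\prob_0$-probability at most $(C_d+1)\,\mean_0[F]/\lambda$.
\end{theorem}

\begin{proof}
Put $w(x)=F(\tau_x\om)$. Extending $F$ by zero to $\Om$ and applying \eqref{eq:wiener}, we see that \eqref{eq:max1} fails with $\prob_0$-probability at most $C_d\,\mean_0[F]/\lambda$. It remains to treat \eqref{eq:max2}.

Write $\mu=\mu^\om(0)$, which is positive on $\Om_0$. For $U\colon\Om_0\to[0,\infty]$ let
\[
RU(\om)\;=\;\sum_{z\sim0}\om_{0z}\,U(\tau_z\om).
\]
By \eqref{eq:reversal}, $\mean_0[RU]=\mean_0[\mu U]$. Define functions on $\Om_0$ by
\begin{equation}\label{eq:recursion}
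U_0=0,\qquad\mu\,U_{k+1}\;=\;\big(F-\lambda+RU_k\big)^+.
\end{equation}
By induction, $U_k\le U_{k+1}$ and $\mean_0[\mu U_k]<\infty$. Moreover,
\[
\mu\,U_{k+1}\;\le\;(F-\lambda)\,\ind_{U_{k+1}>0}+RU_k.
\]
Taking expectations gives
\[
\mean_0\big[(F-\lambda)\,\ind_{U_{k+1}>0}\big]\;\ge\;\mean_0[\mu U_{k+1}]-\mean_0[\mu U_k]\;\ge\;0.
\]
Hence the increasing limit $U=\lim_kU_k$ satisfies $\prob_0[U>0]\le\mean_0[F]/\lambda$.

Now fix $\om$ with $U(\om)=0$ and $\cC_\infty(\om)$ connected, and let $v(x)=U(\tau_x\om)$. Passing to the limit in \eqref{eq:recursion}, we find
\[
\mu^\om(x)\,v(x)\;\ge\;w(x)-\lambda+\sum_{y\sim x}\om_{xy}\,v(y)
\qquad\text{for all }x\in\cC_\infty(\om).
\]
If $v$ is finite at a vertex, it is therefore finite at the neighbors of that vertex. As $v(0)=0$, it is finite on the whole cluster, and $w-\lambda\le-\cL^\om v$. For any subharmonic weight $h$, summation by parts gives
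\[
\sum_xh(x)\big(w(x)-\lambda\big)\;\le\;-\sum_xh(x)\,\cL^\om v(x)\;=\;-\sum_{x\ne0}v(x)\,\cL^\om h(x)\;\le\;0.
\]
Thus \eqref{eq:max2} holds almost surely on $\{U=0\}$.
\end{proof}

\end{document}
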